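# The stochastic KdV equation below $L^2$: global well-posedness and the sharp threshold for unconditional uniqueness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the KdV equation on the line with additive noise is globally well posed in $H^s$ for every $s>-\frac34$, assuming only that the noise is Hilbert–Schmidt into $H^s$. The solution is unique among all adapted distributional solutions that are bounded in $H^s$. The exponent is sharp: already without noise, distributional solutions in $C_tH^s\cap L^2_{t,x}$ are not unique for any $s<-\frac34$. If the noise decays exponentially as $x\to+\infty$, the solution map still extends continuously down to the optimal space $H^{-1}$.

## 1. Introduction

We study real-valued solutions on $\mathbb R$ of
$$du+\big(u_{xxx}-3(u^2)_x\big)\,dt=\phi\,dW,\qquad u(0)=u_0. \tag{1.1}$$
Multiplying $u$ and $\phi$ by $-3$ gives the normalization of [GOT]. Here $W=\sum_kB_ke_k$ is a cylindrical Wiener process on $L^2(\mathbb R)$, with respect to a filtration satisfying the usual conditions. We write $\phi_k=\phi e_k$ and $\mathcal H^s=\mathrm{HS}(L^2;H^s)$.

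### Previous results

De Bouard, Debussche and Tsutsumi [dBDT] proved local well-posedness for $s>-\frac58$ and global well-posedness for $s=0$, under the extra assumption $\phi\in\mathrm{HS}(L^2;\dot H^{-3/8})$. Greco, Oh and Tsugawa [GOT] and Chen and Gu [CG] proved global well-posedness for $s\ge0$ and all $\phi\in\mathcal H^s$. Moreover, [GOT] proves uniqueness in $C_tL^2$, extending Zhou's deterministic theorem [Zh]. Negative $s$ is deferred there to future work.

Without noise, KdV is well posed in $H^{-1}$, in the sense that the solution map extends continuously [KV]. This fails for $s<-1$ [Mo]. Uniqueness at the level of $H^{-1}$ is known for reformulations of the equation: the Gardner equation [KKL] and Green solutions [Ou]. For ordinary distributional solutions of KdV, [Zh] and [KKL] assume $u\in L^\infty_tL^2$. The non-uniqueness results [Ch, GMPR] are on the torus and interpret the nonlinearity in a generalized sense.

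### New results

**Definition.** An *$H^s$ weak solution* on $[0,T]$ is an adapted process whose paths, almost surely, are weakly continuous in $H^s$, belong to $L^2([0,T];L^2_{\rm loc})$, and satisfy
$$\langle u(t),\chi\rangle=\langle u_0+\phi W(t),\chi\rangle+\int_0^t\big(\langle u,\chi'''\rangle-3\langle u^2,\chi'\rangle\big)\,dt' \tag{1.2}$$
for all $t\le T$ and $\chi\in C_c^\infty(\mathbb R)$.

Local square integrability is just what makes $u^2$ locally integrable; no uniformity in $x$ is assumed. Every distributional solution in $L^\infty_tH^s$ has a weakly continuous representative.

**Theorem 1.** *Let $-\frac34<s<0$, $u_0\in H^s$, $\phi\in\mathcal H^s$ and $T>0$. Then (1.1) has exactly one $H^s$ weak solution on $[0,T]$, up to indistinguishability. Its paths lie in $C([0,T];H^s)$. It depends continuously on $(u_0,\phi)\in H^s\times\mathcal H^s$, for convergence in probability in $C([0,T];H^s)$.*

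**Theorem 2.** *Let $\phi=0$ and $u_0=0$. There is a nonzero solution of (1.2) on $[0,1]$ with*
$$u\in L^2([0,1]\times\mathbb R)\cap\bigcap_{s<-3/4}C([0,1];H^s).$$

Below $-\frac34$ a solution must therefore be selected. For $0<a\le1$, let $\mathcal H^s_a$ be the space of $\phi\in\mathcal H^s$ with $e^{ax}\phi\in\mathcal H^{-1}$, with the sum of the two norms.

**Theorem 3.** *Let $-1\le s\le-\frac34$, $0<a\le 1$ and $T>0$. The solution map on $H^1\times\mathcal H^1_a$ has a unique continuous extension to $H^s\times\mathcal H^s_a$, for convergence in probability in $C([0,T];H^s)$. Its values are $H^s$ weak solutions.*

Theorem 1 lowers the regularity in both main theorems of [GOT] by almost three quarters of a derivative. It covers localized space-time white noise, since multiplication by an $L^2$ function belongs to $\mathcal H^s$ for $s<-\frac12$. To our knowledge, the uniqueness in Theorem 1 and the example in Theorem 2 are new even for deterministic KdV. The range $s\ge-1$ in Theorem 3 is optimal by [Mo].

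Three limitations should be noted. We do not decide uniqueness at $s=-\frac34$. We do not know whether the decay assumption in Theorem 3 can be removed. Our uniqueness proof uses adaptedness, which the $C_tL^2$ result of [GOT] does not require.

### Method

The main step (Section 3) is an Onsager-type result: for $s>-\frac34$, the inverse Miura transform of every weak solution solves a stochastic Gardner equation. The Gardner energy identity then forces local smoothing. This allows us to truncate a weak solution in space and compare it with the solution built in Bourgain spaces.

The use of the Miura map for a priori bounds and smoothing comes from [BK, KKL], and the use of a large spectral parameter from [KVZ, KV]. Automatic smoothing for deterministic Green solutions appears in [Ou]. Treating the low frequencies in a maximal-function norm follows [Guo, CG]. Theorem 2 is proved by convex integration with a temporal corrector, in the spirit of [BV, CL]. The one-sided weights in Theorem 3 go back to [Ka, GT].

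## 2. Preliminaries

We write $\partial=\partial_x$, $\mathcal A=\partial_t+\partial^3$ and $S(t)=e^{-t\partial^3}$, and $\|\cdot\|$ is the norm of $L^2(\mathbb R)$. For dyadic $K\ge1$, $f_K=P_Kf$ denotes the Littlewood–Paley piece, with $P_1$ containing all low frequencies. Put
$$\Delta_hf(t)=f(t+h)-f(t),\qquad D_hf(t)=f(t+h)-S(h)f(t).$$
Let $\eta=c\,e^{-1/(1-x^2)}\mathbf 1_{|x|<1}$ have integral one, so that $0\le\eta\le1$. For $\zeta\in C_c^\infty$, $\tilde\zeta$ is a test function equal to $1$ on $\operatorname{supp}\zeta$. The space $X^{\nu,b}$ has norm $\|S(-t)f\|_{H^b_tH^\nu_x}$, and is restricted to $[0,T]$ unless another interval is indicated. Constants may depend on $T$.

### Quoted results

**(Q1) Linear estimates** [KPV91, Tao]. For $|t|\le T$, the kernel of $\partial^jP_K^2S(t)$ is $O(K^{j-1/2}|t|^{-1/2})$. We use the Kato smoothing estimates
$$\|\partial S(t)f\|_{L^\infty_xL^2_t}\lesssim\|f\|,\qquad \|\zeta S(t)f\|_{L^2_TH^{\nu+1}}\lesssim\|f\|_{H^\nu},\qquad \|\zeta g\|_{L^2_TH^{\nu+1}}\lesssim\|g\|_{X^{\nu,b}} \tag{2.1}$$
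and their duals. Here $\nu\in\mathbb R$, $b>\frac12$, and the constants are uniform over translates of $\zeta\in C_c^\infty$. For $b=\frac12+\delta$ with $\delta>0$ small and $I\subset[0,T]$,
$$\|v\|_{X^{\nu,b}(I)}\lesssim\|v(\inf I)\|_{H^\nu}+\|\mathcal Av\|_{X^{\nu,b-1}(I)},\qquad \|G\|_{X^{\nu,b-1}(I)}\lesssim|I|^\delta\|G\|_{X^{\nu,b-1+\delta}(I)}.$$

**(Q2) The bilinear estimate** [KPV96]. For $-\frac34<\nu<-\frac12$ and $b=\frac12+\delta$ with $\delta>0$ sufficiently small,
$$\|\partial(fg)\|_{X^{\nu,b-1+\delta}}\lesssim\|f\|_{X^{\nu,b}}\|g\|_{X^{\nu,b}}.$$

**(Q3) Regular solutions** [dBD, GOT]. For $(u_0,\phi)\in H^1\times\mathcal H^1$ there is a unique adapted solution with paths in $C([0,T];H^1)$, and $\mathbb E\sup_t\|u\|^2<\infty$. We call such pairs and solutions *regular*.

**(Q4)** [KV]. For $\phi=0$, the solution map extends continuously to a map $H^{-1}\to C([0,T];H^{-1})$. This is used only for Theorem 3.

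### The Miura map

For $\kappa\ge1$ let $R=R_\kappa=(2\kappa-\partial)^{-1}$, so that $Rf(x)=\int_x^\infty e^{-2\kappa(y-x)}f(y)\,dy$. A *weight* is a function $\omega>0$ with $|\omega'|\le\omega$. The kernel of $\omega R\omega^{-1}$ is at most $e^{-\kappa(y-x)}\mathbf 1_{y>x}$. Hence
$$\|\omega Rf\|_{L^q}\le\kappa^{-1+\frac1p-\frac1q}\|\omega f\|_{L^p},\qquad 1\le p\le q\le\infty. \tag{2.2}$$

If $\|Ru\|<\kappa^{1/2}/10$, the contraction $w\mapsto Ru-R(w^2)$ gives a solution $w=\Gamma_\kappa(u)$ of
$$u=2\kappa w-w_x+w^2,\qquad \tfrac12\|Ru\|\le\|w\|\le2\|Ru\|.$$
We call $\kappa$ *admissible* for $u$ if $\|R_\kappa u\|\le\kappa^{1/2}/100$. Every larger parameter is then admissible too.

Let $\mathcal T_w=(2\kappa+2w-\partial)^{-1}=(1+2Rw)^{-1}R$. A Neumann series and subtraction give
$$\|\omega\mathcal T_wf\|\le2\|\omega Rf\|,\qquad \Gamma_\kappa(u_1)-\Gamma_\kappa(u_2)=\mathcal T_{(w_1+w_2)/2}(u_1-u_2). \tag{2.3}$$
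The map $\Gamma_\kappa$ is smooth with bounded derivatives. Its first two derivatives are $f\mapsto\mathcal T_wf$ and $(f,g)\mapsto-2\mathcal T_w(\mathcal T_wf\,\mathcal T_wg)$. For $0\le r<\frac12$ we have $R:L^1\to H^r$, so $\|w\|_{H^r}\lesssim_\kappa\|u\|_{H^{r-1}}$.

We also have, with absolute constants,
$$\kappa^{1/2}\|\omega w\|_{L^\infty}\lesssim\|\omega u\|\sim\|\omega w_x\|+\kappa\|\omega w\|. \tag{2.4}$$
Indeed, $w=\mathcal T_{w/2}u$ bounds $\kappa\|\omega w\|$. Then $w=Ru-R(w^2)$ bounds $\|\omega w\|_{L^\infty}$, and the Miura relation bounds $\|\omega w_x\|$. The converse follows from the Miura relation and $\kappa^{1/2}\|f\|_{L^\infty}\lesssim\|f'\|+\kappa\|f\|$.

With $F(w)=6\kappa w^2+2w^3$, Miura's identity reads
$$u_{xxx}-3(u^2)_x=(2\kappa+2w-\partial)(w_{xxx}-F(w)_x).$$
Itô's formula therefore leads formally to the *stochastic Gardner equation*
$$dw+(w_{xxx}-F(w)_x)\,dt=\mu\,dt+\sum_k\sigma_k\,dB_k,\qquad \sigma_k=\mathcal T_w\phi_k,\quad \mu=-\mathcal T_w\sum_k\sigma_k^2. \tag{2.5}$$
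By (2.2) and (2.3),
$$\|\omega\sigma_k\|\le2\|\omega R\phi_k\|,\qquad \|\omega\mu\|\le2\kappa^{-1/2}\sum_k\|\omega\sigma_k\|\,\|\sigma_k\|. \tag{2.6}$$

## 3. Weak solutions solve the Gardner equation

In this section $u$ is an $H^s$ weak solution with $-\frac34<s<-\frac12$, and $r=s+1$. Larger $s$ is covered by lowering it. Constants may be random.

Test (1.2) with the $\chi\in C_c^\infty$ satisfying $\chi'=\eta(\cdot-y)-\eta$. Since $\|\chi\|_{H^4}\lesssim\langle y\rangle^{1/2}$, we get $\int_0^T\!\int\eta(x-y)u^2\lesssim\langle y\rangle^{1/2}$. Thus, with $\rho=\langle x\rangle^{-2}$,
$$\int_0^T\!\!\int\rho\,u^2\,dx\,dt<\infty\quad\text{a.s.} \tag{3.1}$$

For $f$ on $\mathbb R^2$, let $\|f\|_{\mathcal U}$ be the $\ell^2$ norm of the least sequence $(c_K)$ such that, for all $h$,
$$\|f_K\|_{L^2_{t,x}}\le c_K,\qquad \|f_K\|_{L^\infty_tL^2_x}\le K^{3/4}c_K,\qquad \|D_hf_K\|_{L^2_{t,x}}\le(K^2|h|)^{3/8}c_K. \tag{3.2}$$
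This norm is translation invariant. Since $|e^{ih\xi^3}-1|\lesssim|h\xi^3|^{3/8}$,
$$\|\Delta_hf\|_{L^2_tH^{-9/8}}\lesssim|h|^{3/8}\|f\|_{\mathcal U}. \tag{3.3}$$

The next lemma is where the exponent $-\frac34$ first enters.

**Lemma 3.1.** *Almost surely, $\mathbf 1_{[0,t_0]}(t)\rho(x)u(t,x-z)$ is bounded in $\mathcal U$, uniformly for $t_0\le T$ and $|z|\le1$.*

*Proof.* First let $z=0$ and $f=\mathbf 1_{[0,t_0]}\rho u$. The first two bounds in (3.2) follow from (3.1) and $\|f_K(t)\|\lesssim K^{-s}$. For the third we may assume $0<h\le K^{-2}$.

We have $d(\rho u)+\partial^3(\rho u)\,dt=(G^1+G^2)\,dt+\rho\phi\,dW$, where
$$G^1=3\partial(\rho u^2)-3\rho'u^2,\qquad G^2=3\partial^2(\rho'u)-3\partial(\rho''u)+\rho'''u.$$
Accordingly, write $g(t):=S(-t)P_K(\rho u)(t)=g(0)+g^1+g^2+g^3$. Let $g^j[I]$ denote the increment of $g^j$ over an interval $I$.

The Wiener integral $\int_0^tS(-t')\rho\phi\,dW$ is a.s. $\frac38$-Hölder in $H^s$, so
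$$\|g^3[I]\|\lesssim K^{-s}|I|^{3/8}.$$
The dual of the first estimate in (2.1), together with $\|G\|_{L^1_xL^2_t}\lesssim\|\langle x\rangle G\|_{L^2_{t,x}}$, gives
$$\|g^2[I]\|^2\lesssim K^2\int_Id_K^2\,dt,\qquad d_K=\sum_{j=1}^3\|\langle x\rangle P_K(\rho^{(j)}u)\|.$$
(The term $\rho'''u$ needs only Minkowski's inequality.) By (3.1), $\sum_K\int_0^Td_K^2<\infty$. Finally, with $m(t)=\int\rho u^2dx$, the kernel bound in (Q1) gives
$$|\langle\dot g^1(t),\dot g^1(t')\rangle|\lesssim K^{3/2}|t-t'|^{-1/2}m(t)m(t').$$

Divide $[0,t_0]$ into $n$ intervals $I$ with $\int_Im\lesssim1/n$. We have $(h-|t-t'|)_+=h-\min(h,|t-t'|)$ and $\min(h,|t-t'|)\le h^{1/2}|t-t'|^{1/2}$. Hence, for each $I$,
$$\begin{aligned}\int_{\mathbb R}\|g^1[I\cap(t,t+h)]\|^2dt&=\iint_{I\times I}(h-|t-t'|)_+\langle\dot g^1(t),\dot g^1(t')\rangle\,dt\,dt'\\&\lesssim h\|g^1[I]\|^2+K^{3/2}h^{1/2}n^{-2}.\end{aligned}$$
Since $\|g\|\lesssim K^{-s}$, we also have $\|g^1[I]\|^2\lesssim K^{-2s}+K^2\int_Id_K^2$.

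The times $t$ for which $[t,t+h]$ contains an endpoint of some $I$ form a set of measure at most $(n+1)h$. On that set we use $\|f_K\|\lesssim K^{-s}$. Summing all contributions,
$$\|D_hf_K\|_{L^2_{t,x}}^2\lesssim nhK^{-2s}+\frac{K^{3/2}h^{1/2}}n+hK^2\int_0^Td_K^2+h^{3/4}K^{-2s}.$$
Take $n=\lceil K^{3/4+s}h^{-1/4}\rceil$. The right side is then at most a constant times
$$(K^2h)^{3/4}\Big(K^{-(s+3/4)}+\int_0^Td_K^2\Big),$$
and the last factor is summable in $K$.

For general $z$, translate and replace $\rho$ by $\rho(\cdot+z)$. All bounds are uniform in $|z|\le1$. For the Wiener integral, this follows by viewing it as a process in the Hilbert space $H^1_z([-1,1];H^s)$. ∎

Define
$$\|p\|_{\mathcal P}=\|p\|_{L^\infty_tC^{1/2}_x}+\sup_h|h|^{-3/8}\|\Delta_hp\|_{L^2_tL^\infty_x}.$$

**Lemma 3.2.** *For large dyadic $M$,*
$$\Big|\iint p\,f^1f^2\,RP_Mf^3\,dx\,dt\Big|\lesssim M^{-1/16}\|p\|_{\mathcal P}\prod_{j=1}^3\|f^j\|_{\mathcal U}.$$

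*Proof.* Normalize all four norms to one. By Bernstein's inequality, $\|f^j_K\|_{L^\infty_{t,x}}\lesssim K^{5/4}$. So $RP_Mf^3$ is $O(M^{-1})$ in $L^2_{t,x}$ and $O(M^{1/4})$ in $L^\infty_{t,x}$.

Replace $p$ by a spatial mollification with frequencies $|\xi_0|\le cM^{3/4}$, where $c$ is small. The error is $O(M^{-3/8}M^{1/4})$. Next remove the pieces $K\le M^{3/4}$ from $f^1$ and $f^2$. The error is $O(M^{15/16}M^{-1})$.

What remains is $M^{-1}$ times a sum of terms $\iint p\,f^1_{K_1}f^2_{K_2}\tilde f^3_{K_3}$, with $K_1,K_2>M^{3/4}$ and $K_3=M$. Here $\tilde f^3_M=MRf^3_M$ satisfies (3.2) up to a constant. Let $k$ and $K$ be the smallest and largest $K_j$. A term vanishes unless the two largest are comparable. When $\xi_0+\xi_1+\xi_2+\xi_3=0$,
$$|\xi_1^3+\xi_2^3+\xi_3^3|=\big|3\xi_1\xi_2\xi_3+O(|\xi_0|K^2)\big|>4L\qquad\text{for some }L\sim kK^2 .$$

Let $\theta$ be a Schwartz function of integral one with $\operatorname{supp}\hat\theta\subset[-1,1]$. Put
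$$Qf(t)=\int L\theta(Lh)S(-h)f(t+h)\,dh,\qquad Q_0p(t)=\int L\theta(Lh)p(t+h)\,dh.$$
The time frequency of $Qf$ lies within $L$ of $\xi^3$, and that of $Q_0p$ within $L$ of $0$. So the integral vanishes when $Q_0$ is applied to $p$ and $Q$ to the other three factors. These operators are bounded in all the norms used. It therefore suffices to estimate terms in which one factor carries $1-Q$ or $1-Q_0$.

Let $c',c''$ be the coefficients in (3.2) of the two highest-frequency factors.

- If $1-Q$ falls on one of these two factors, put both in $L^2_{t,x}$ and the others in $L^\infty_{t,x}$.
- If it falls on the lowest-frequency factor, that factor is $O(k^{5/4}L^{-3/8})$ in $L^2_tL^\infty_x$. Put the two highest in $L^\infty_tL^2_x$ and $L^2_{t,x}$.
- If $1-Q_0$ falls on $p$, that factor is $O(L^{-3/8})$ in $L^2_tL^\infty_x$. Put the lowest-frequency factor in $L^\infty_{t,x}$ and the two highest as in the previous case.

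Each case gives $k^{5/4}K^{3/4}L^{-3/8}c'c''\sim k^{7/8}c'c''$. Sum over $k\le M$, and use Cauchy–Schwarz in the two largest frequencies. The total is $O(M^{-1}M^{7/8})$. ∎

**Proposition 3.3.** *Let $\tau\le T$ be a stopping time such that $\kappa$ is admissible for $u(t)$ for all $t\le\tau$. Then $w=\Gamma_\kappa(u)$ solves (2.5) on $[0,\tau]$ in the sense of distributions.*

*Proof.* **Step 1: mollification.** Let $\eta_\varepsilon=\varepsilon^{-1}\eta(\cdot/\varepsilon)$ and
$$u^\varepsilon=\eta_\varepsilon*u,\qquad w^\varepsilon=\Gamma_\kappa(u^\varepsilon),\qquad \mathcal C^\varepsilon=\eta_\varepsilon*(u^2)-(u^\varepsilon)^2.$$
Fix $\chi\in C_c^\infty$ and let $p^\varepsilon=\mathcal T_{w^\varepsilon}^*\chi$. Explicitly,
$$p^\varepsilon(x)=\int_{-\infty}^x\chi(z)\,e^{-2\int_z^x(\kappa+w^\varepsilon)}dz,\qquad p^\varepsilon_x=\chi-2(\kappa+w^\varepsilon)p^\varepsilon. \tag{3.4}$$
The exponential is $O(e^{-\kappa(x-z)})$, so $|p^\varepsilon|\lesssim e^{-|x|}$. Itô's formula and Miura's identity give
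$$d\langle w^\varepsilon,\chi\rangle=\big[\langle w^\varepsilon,\chi'''\rangle-\langle F(w^\varepsilon),\chi'\rangle+\langle\mu^\varepsilon,\chi\rangle-3\langle\mathcal C^\varepsilon,p^\varepsilon_x\rangle\big]dt+\sum_k\langle\sigma^\varepsilon_k,\chi\rangle dB_k,$$
where $\sigma^\varepsilon_k,\mu^\varepsilon$ are built from $w^\varepsilon$ and $\eta_\varepsilon*\phi_k$.

To justify this, apply Itô's formula to the $H^3$-valued semimartingale $\zeta(x/n)u^\varepsilon$, where $\zeta$ is a cutoff equal to $1$ near $0$. For large $n$ it stays in the domain of $\Gamma_\kappa$. Then let $n\to\infty$, using (3.1) and the exponential decay in (3.4).

As $\varepsilon\to0$, $w^\varepsilon(t)\to w(t)$ in $L^2$ for every $t\le\tau$, boundedly in $H^r\subset L^4$. Thus all terms other than the one containing $\mathcal C^\varepsilon$ converge in probability to the terms of (2.5). Also $w$ is continuous in $L^2_{\rm loc}$, by (2.3) and the weak continuity of $u$ in $H^s$. It remains to show that a.s.
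$$\int_0^{t_0}\langle\mathcal C^\varepsilon,p^\varepsilon_x\rangle\,dt\to0\qquad\text{for all }t_0\le\tau. \tag{3.5}$$

**Step 2: $p=\mathbf 1_{[0,t_0]}\rho^{-3}p^\varepsilon$ is bounded in $\mathcal P$.** By (3.4), $p$ is bounded in $L^\infty_tH^1\subset L^\infty_tC^{1/2}$.

For $t,t'\le t_0$ let $\bar w$ be the average of $w^\varepsilon(t)$ and $w^\varepsilon(t')$. For $z\in\operatorname{supp}\chi$ and $x>z$, (2.3) gives
$$\int_z^x\big(w^\varepsilon(t)-w^\varepsilon(t')\big)=\langle\rho u^\varepsilon(t)-\rho u^\varepsilon(t'),\psi\rangle,\qquad \psi=\rho^{-1}\mathcal T_{\bar w}^*\mathbf 1_{[z,x]}.$$
The kernel in (3.4) shows that $\|\psi\|_{L^2\cap L^\infty}\lesssim\langle x\rangle^3$. Moreover,
$$\psi'=\rho^{-1}\mathbf 1_{[z,x]}-(2\kappa+2\bar w+\rho'/\rho)\psi .$$
This gives the same bound in $H^1$. Since $\bar w$ is bounded in $H^{1/8}$, it then gives $\|\psi\|_{H^{9/8}}\lesssim\langle x\rangle^3$. By (3.4) and the mean value theorem,
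$$\|p(t)-p(t')\|_{L^\infty}\lesssim\|\rho u^\varepsilon(t)-\rho u^\varepsilon(t')\|_{H^{-9/8}}.$$
Lemma 3.1 bounds $\mathbf 1_{[0,t_0]}\rho u^\varepsilon$ in $\mathcal U$, so (3.3) gives the required time regularity. The jumps of $p$ at $0$ and $t_0$ contribute $O(\min(|h|,T)^{1/2})$.

**Step 3: proof of (3.5).** By (3.1), $\rho\,\mathcal C^\varepsilon\to0$ in $L^1_{t,x}$. We have
$$\rho w^\varepsilon=R(\rho u^\varepsilon)-R(\rho'Ru^\varepsilon)-\rho R\big((w^\varepsilon)^2\big),$$
and the last two terms are uniformly bounded. So, for fixed $M_0$,
$$p^\varepsilon_x=-2\rho^{-1}p^\varepsilon\sum_{M>M_0}RP_M(\rho u^\varepsilon)+O_{M_0}(\rho).$$
The last term contributes $o(1)$ to (3.5). For the sum, write
$$\rho^2\mathcal C^\varepsilon=\int\eta_\varepsilon(z)\big(\rho\,u(\cdot-z)\big)^2dz-(\rho u^\varepsilon)^2.$$
Lemmas 3.1 and 3.2 and Step 2 bound its contribution by $O(M_0^{-1/16})$, uniformly in $\varepsilon$. Let $\varepsilon\to0$ and then $M_0\to\infty$. ∎

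## 4. Energy identity and local smoothing

In Proposition 3.3, (2.4) gives $w\in L^\infty_tL^2\cap L^2_tH^1_{\rm loc}$. Hence $F(w)\in L^2_tL^2_{\rm loc}$. Mollifying (2.5), applying Itô's formula and passing to the limit, we obtain for $\varphi\in C_c^\infty$
$$\begin{aligned}d\int\varphi w^2={}&-\int\big(3\varphi'w_x^2-\varphi'''w^2+\varphi'(8\kappa w^3+3w^4)\big)dx\,dt\\&+\int\varphi\Big(2w\mu+\sum_k\sigma_k^2\Big)dx\,dt+2\sum_k\langle\varphi w,\sigma_k\rangle\,dB_k.\end{aligned}\tag{4.1}$$
By (2.4),
$$\int\omega^2\big(w^2+\kappa|w|^3+w^4\big)\lesssim\big(\kappa^{-2}+\kappa^{-1/2}\|w\|\big)\|\omega u\|^2. \tag{4.2}$$
Together with (3.1), this extends (4.1) to all $\varphi$ that decay exponentially with their derivatives. For regular solutions $w\in C_tH^2$, and (4.1) holds for all bounded $\varphi$ with bounded derivatives.

Let $\omega_y=\operatorname{sech}(x-y)$ and $\varphi_y=\tanh(x-y)$, so that $\varphi_y'=\omega_y^2$. Write $w_\kappa=\Gamma_\kappa(u)$. For a given stopping time $\tau$, put
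$$N(y)=\mathbb E\int_0^\tau\|\omega_yu\|^2dt,\qquad J_\kappa(y)=\mathbb E\int_0^\tau\|\omega_y\partial w_\kappa\|^2dt.$$
By (2.4),
$$J_\kappa(y)\lesssim N(y)\lesssim J_\kappa(y)+\kappa^2\,\mathbb E\int_0^\tau\|\omega_yw_\kappa\|^2dt. \tag{4.3}$$

### Arbitrary weak solutions

Let $u,s,r$ be as in Section 3. For $A>\|u_0\|_{H^s}$, let $\tau_A$ be the first time, capped at $T$, at which $\|u(t)\|_{H^s}$ or $\int_0^t\!\int\rho u^2$ exceeds $A$. By lower semicontinuity, both are at most $A$ on $[0,\tau_A]$. Almost surely, $\tau_A=T$ for large $A$.

**Proposition 4.1.** *For every $r'<r$,* $\displaystyle\sup_y\mathbb E\int_0^{\tau_A}\|\omega_yu\|_{H^{r'}}^2dt<\infty$.

*Proof.* Take $\tau=\tau_A$; then each $N(y)$ is finite. All large $\kappa$ are admissible, and $\|w_\kappa\|+\|R_\kappa\phi\|_{\mathcal H^0}\lesssim\kappa^{-r}$. Take expectations in (4.1) with $\varphi=\varphi_y-\varphi_z$. Using (2.6), (4.2) and $r<\frac12$, we get
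$$|J_\kappa(y)-J_\kappa(z)|\lesssim\kappa^{-2r}\big(1+N(y)+N(z)\big). \tag{4.4}$$

Next, $J_\kappa(0)\to0$ as $\kappa\to\infty$. Indeed, $\partial w_\kappa=(2\kappa R_\kappa-1)(u-w_\kappa^2)$. The operators $2\kappa R_\kappa-1$ are uniformly bounded on $L^2(\omega_0^2dx)$ and tend strongly to zero. Also $\|\omega_0w_\kappa^2\|\lesssim\kappa^{-1/2-r}\|\omega_0u\|$. Dominated convergence applies.

Insert (4.4) with $z=0$ into (4.3), and absorb $N(y)$ for large $\kappa$. For fixed $\kappa$, the last term of (4.3) is bounded and tends to zero as $|y|\to\infty$. Hence $N$ is bounded, and
$$\limsup_{|y|\to\infty}N(y)\lesssim J_\kappa(0)+\kappa^{-2r}.$$
Letting $\kappa\to\infty$ shows that $N(y)\to0$ as $|y|\to\infty$. Now let $z\to\infty$ in (4.4) to get $\sup_yJ_\kappa(y)\lesssim\kappa^{-2r}$.

Finally, for large dyadic $\kappa$ and $w=w_\kappa$, the Miura relation and Bernstein's inequality give
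$$\|P_\kappa(\omega_yu)\|\lesssim\|\omega_yw_x\|+\|(\omega_yw)_x\|+\kappa^{-1/2}\|(\omega_yw^2)_x\|_{L^1}\lesssim\|\omega_yw_x\|+\kappa^{-r}.$$
Square, multiply by $\kappa^{2r'}$, integrate and sum. ∎

### Uniform bounds for regular solutions

For a regular solution, let $\tau^\kappa$ be the first time, capped at $T$, at which $\|R_\kappa u\|\ge\kappa^{1/2}/100$. Parts (c) and (d) below are needed only for Theorem 3.

**Proposition 4.2.** *Let $-1\le s<0$. Consider a family of regular pairs that is precompact in $H^s\times\mathcal H^s$. The following limits are uniform over the family. In (b)–(d), $\kappa$ is large and fixed.*

(a) $\mathbb P(\tau^\kappa<T)\to0$ *as* $\kappa\to\infty$.

(b) $\mathbb E\sup_{t\le\tau^\kappa}\|P_{>K}u\|_{H^s}^2\to0$ *as* $K\to\infty$.

(c) $\sup_y\mathbb E\int_0^{\tau^\kappa}\|\omega_y(u-2\lambda w_\lambda)\|^2dt\to0$ *as* $\lambda\to\infty$.

(d) $\mathbb E\sup_{t\le\tau^\kappa}\|R_\kappa u\|^2_{L^2(|x|>2Y)}\to0$ *as* $Y\to\infty$.

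*Proof.* Take $\tau=\tau^\kappa$, and let $E_\lambda=\|R_\lambda u_0\|^2+T\|R_\lambda\phi\|^2_{\mathcal H^0}$. For $\lambda\ge\kappa$, apply (4.1) to $w_\lambda$ with $\varphi=1$. By (2.6) and the Burkholder–Davis–Gundy inequality,
$$\mathbb E\sup_{t\le\tau}\|R_\lambda u\|^2\lesssim E_\lambda.$$
By precompactness, $E_\lambda\to0$ uniformly. This proves (a), and (b) for $s=-1$. For $0<r=s+1<1$ we have, with dyadic sums,
$$\|P_{>K}u\|^2_{H^s}\lesssim\sum_{\lambda\ge K}\lambda^{2r}\|R_\lambda u\|^2,\qquad \sum_{\lambda\geq1}\lambda^{2r}E_\lambda\lesssim\|u_0\|_{H^s}^2+\|\phi\|^2_{\mathcal H^s}.$$
The tails of the last series are uniformly small on precompact sets. This proves (b).

Next apply (4.1) to $w_\lambda$ with $\varphi=1+\varphi_y$. Since $\|w_\lambda\|\le\kappa^{1/2}$, (4.2) gives
$$J_\lambda(y)\lesssim E_\lambda+(\kappa/\lambda)^{1/2}N(y).$$
By (Q3), $N(y)$ is finite. Taking $\lambda$ to be a large multiple of $\kappa$ in (4.3), we find that $N$ is uniformly bounded. Therefore $\sup_yJ_\lambda(y)\to0$. This proves (c), because $u-2\lambda w_\lambda=w_\lambda^2-\partial w_\lambda$ and $\|\omega_yw_\lambda^2\|^2\lesssim(\kappa/\lambda)\|\omega_yu\|^2$.

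For (d), let
$$\varphi=\frac1Y\int_Y^{2Y}(2+\varphi_y-\varphi_{-y})\,dy.$$
Then $\sqrt\varphi$ is a bounded weight, $\varphi\ge1$ on $|x|\ge2Y$, and $\varphi\to0$ locally uniformly as $Y\to\infty$. Apply (4.1) to $w_\kappa$. By (2.3) and (2.6), the initial term and the noise terms are controlled by $\|\sqrt\varphi Ru_0\|+\|\sqrt\varphi R\phi\|_{\mathcal H^0}$, which tends to zero uniformly. By (4.2), (4.3) and (c), the remaining terms are bounded in expectation by a constant times
$$\frac1Y\int_{Y<|y|<2Y}N(y)\,dy\lesssim o_{\lambda\to\infty}(1)+\frac{\lambda^2\kappa}Y.$$
So $\mathbb E\sup_{t\le\tau}\|\sqrt\varphi\,w_\kappa\|^2\to0$ uniformly. Finally, $Ru=w_\kappa+R(w_\kappa^2)$ gives $\|\sqrt\varphi Ru\|\le2\|\sqrt\varphi\,w_\kappa\|$. ∎

## 5. Theorem 1: existence and continuous dependence

Fix $-\frac34<\nu<\min(s,-\frac12)$ and $b=\frac12+\delta$, where $\delta<(s-\nu)/8$ is small enough for (Q2). Let $(\zeta_j)_{j\in\mathbb Z}$ be a smooth partition of unity by integer translates. Define
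$$\|Z\|_{\mathcal Z}^2=\sum_j\|\zeta_jZ\|^2_{C_TH^1},\qquad \mathcal X=X^{\nu,b}+\mathcal Z.$$
By (2.1), $\mathcal X$ embeds in $C_TH^\nu$, and $\sup_j\|\tilde\zeta_jf\|_{L^2_TH^{\nu+1}}\lesssim\|f\|_{\mathcal X}$. Since $0<\nu+1<1$,
$$\|Zf\|^2_{L^2_TH^{\nu+1}}\lesssim\sum_j\|\zeta_jZ\|^2_{C_TH^1}\|\tilde\zeta_jf\|^2_{L^2_TH^{\nu+1}}\lesssim\|Z\|_{\mathcal Z}^2\|f\|^2_{\mathcal X}.$$
Combining this with (Q1) and (Q2), for $I\subset[0,T]$,
$$\|\partial(fg)\|_{X^{\nu,b-1}(I)}\lesssim|I|^\delta\|f\|_{\mathcal X(I)}\|g\|_{\mathcal X(I)}. \tag{5.1}$$

Contraction on short intervals now gives the following. If $\|q\|_{\mathcal X}\le B$, the equation $\mathcal Av=\partial(qv)+G$ with given $v(0)$ has a unique solution in $X^{\nu,b}$, and
$$\|v\|_{X^{\nu,b}}\le C(B)\big(\|v(0)\|_{H^\nu}+\|G\|_{X^{\nu,b-1}}\big). \tag{5.2}$$

**Lemma 5.1.** *The stochastic convolution $\Psi(t)=\int_0^tS(t-t')\phi\,dW$ satisfies $\mathbb E\|\Psi\|_{\mathcal X}^2\lesssim\|\phi\|_{\mathcal H^s}^2$.*

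*Proof.* Let $\Lambda$ be the Fourier multiplier $\langle\xi\rangle^8$, and let $\mathcal K(t)=\mathbf 1_{t>0}e^{-t\Lambda}S(t)$. Put $Z(t)=\int_0^t\mathcal K(t-t')\phi\,dW$ and $Y=\Psi-Z$.

We have $S(-t)Y(t)=\int_0^t(1-e^{-(t-t')\Lambda})S(-t')\phi\,dW$. With $\gamma=(s-\nu)/4$, Itô's isometry gives
$$\mathbb E\|D_hY(t)\|_{H^\nu}^2\lesssim\sum_k\int\langle\xi\rangle^{2\nu}\min(h,h^2\langle\xi\rangle^8)|\hat\phi_k|^2d\xi\lesssim h^{1+\gamma}\|\phi\|^2_{\mathcal H^s}.$$
Since $2b<1+\gamma$, this bounds $\mathbb E\|Y\|^2_{X^{\nu,b}}$.

For $Z$, uniformly in $t$,
$$\mathbb E\|\zeta_j\Delta_hZ(t)\|_{H^1}^2\le d_j(h)^2:=\int_{\mathbb R}\|\zeta_j\Delta_h\mathcal K(t')\phi\|^2_{\mathcal H^1}dt'.$$
The symbol of $\Delta_h\mathcal K$ has squared $L^2_t$ norm $\lesssim\min(h,\langle\xi\rangle^{-8})\le h^{1/2}\langle\xi\rangle^{-4}$. Hence $\sum_jd_j(h)^2\lesssim h^{1/2}\|\phi\|^2_{\mathcal H^{-1}}$. Dyadic chaining with eighth Gaussian moments gives
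$$\big(\mathbb E\|\zeta_jZ\|^2_{C_TH^1}\big)^{1/2}\lesssim\sum_{n\ge0}2^{n/8}d_j(2^{-n}T).$$
Taking the $\ell^2_j$ norm completes the proof. ∎

Let regular pairs $(u_0^n,\phi^n)$ converge to $(u_0,\phi)$ in $H^s\times\mathcal H^s$, with solutions $u^n$. By Proposition 4.2(a),(b) and Lemma 5.1,
$$\beta_n=\|u^n\|_{C_TH^s}+\|\Psi^n\|_{\mathcal X}$$
is bounded in probability.

The function $y^n=u^n-\Psi^n$ solves $\mathcal Ay^n=3\partial(y^n+\Psi^n)^2\in C_TL^2$, so it lies in $X^{\nu,b}$. On any interval of length $c(\beta_n)$, (5.1) gives by contraction a solution of this equation with the same initial value and norm $O(\beta_n)$. It equals $y^n$ by (5.2). Covering $[0,T]$ by such intervals, we see that $\|u^n\|_{\mathcal X}$ is bounded in probability.

Now
$$\mathcal A(y^n-y^m)=3\partial\big((u^n+u^m)(y^n-y^m+\Psi^n-\Psi^m)\big).$$
By (5.1), (5.2) and Lemma 5.1, $(u^n)$ is Cauchy in probability in $\mathcal X\subset C_TH^\nu\cap L^2_TL^2_{\rm loc}$. By Proposition 4.2(a),(b), it is also Cauchy in probability in $C_TH^s$.

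The limit $u^*$ is an $H^s$ weak solution with paths in $C_TH^s\cap\mathcal X$. It does not depend on the approximating sequence or on $(\nu,b)$. Since every convergent sequence of regular pairs gives a Cauchy sequence of solutions, the map $(u_0,\phi)\mapsto u^*$ is continuous.

## 6. Theorem 1: uniqueness

We may assume $s<-\frac12$; again $r=s+1$. Let $u$ be any $H^s$ weak solution, and put $v=u-u^*$.

**Lemma 6.1.** *There is $\nu'\in(-\frac34,s)$ with the following property. For all $b>\frac12$ close to $\frac12$ and all $\zeta\in C_c^\infty$, the norm $\|\zeta(\cdot-y)v\|_{X^{\nu',b}}$ is a.s. finite and tends to zero in probability as $|y|\to\infty$.*

*Proof.* Let $\tau$ be the smaller of the times $\tau_A$ for $u$ and $u^*$. Fix $\frac14<r'<r$ and an admissible $\kappa$, and let $w=\Gamma_\kappa(u)$. Write
$$[f]_\alpha^2=\mathbb E\int_0^\tau\|f\|^2_{H^\alpha}dt,$$
where differences are integrated only over $t+h\le\tau$. All bounds below are uniform over translates of $\zeta$.

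We know that $w$ is bounded in $H^r$. By (2.4) and Proposition 4.1, $[\zeta w]_1\lesssim1$. Also
$$\|\zeta w^2\|_{H^{r'}}+\|\zeta w^3\|_{H^{r'}}\lesssim\|\tilde\zeta w\|_{L^\infty}+\|\tilde\zeta w\|_{L^\infty}^2\lesssim\|\tilde\zeta w\|_{H^1}.$$
The Miura relation and Proposition 4.1 therefore give $[\zeta w]_{r'+1}\lesssim1$. By Proposition 3.3,
$$d(\zeta w)+\partial^3(\zeta w)\,dt=G\,dt+\sum_k\zeta\sigma_k\,dB_k,\qquad G=[\partial^3,\zeta]w+\zeta F(w)_x+\zeta\mu.$$
Here $G$ is supported in $\operatorname{supp}\zeta$, and $[G]_{r'-1}\lesssim1$. From $\sigma_k=R\phi_k-2R(w\sigma_k)$ we get $\sum_k\|\sigma_k\|^2_{H^r}\lesssim1$. The dual of (2.1) and Itô's isometry yield
$$[D_h(\zeta w)]_{r'}\lesssim h^{1/2}.$$

Put $z=\zeta w$. The estimate
$$\|(S(h)-1)f\|_{H^\alpha}\lesssim h^{1/2}\|f\|_{H^{\alpha+3/2}} \tag{6.1}$$
gives $[\Delta_hz]_{r'-1/2}\lesssim h^{1/2}$. Because $\frac14<r'<\frac12$, multiplication maps $H^{r'}\times H^{r'-1/2}$ into $H^{2r'-1}$. Hence $[\Delta_h(z^2)]_{r'-1}\lesssim h^{1/2}$. By interpolation,
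$$\|z^2\|_{H^{r'+1/2}}\lesssim\|z\|_{L^\infty}\|z\|_{H^{r'+1/2}}\lesssim\|z\|\,\|z\|_{H^{r'+1}}.$$
So (6.1) gives $[D_h(z^2)]_{r'-1}\lesssim h^{1/2}$.

Now $\zeta u=(2\kappa-\partial)(\zeta w)+\zeta'w+(\zeta w)(\tilde\zeta w)$. Polarizing the last bound, and treating $u^*$ in the same way, we obtain
$$[D_h(\zeta v)]_{r'-1}\lesssim h^{1/2}. \tag{6.2}$$

The noise cancels in the equation for $v$. Thus
$$\|\mathcal A(\zeta v)\|_{H^{-2}}\lesssim1+\|\tilde\zeta u\|^2+\|\tilde\zeta u^*\|^2.$$
Since $\|f\|^2\le\|f\|_{H^{-3/4}}^{1/2}\|f\|_{H^{1/4}}^{3/2}$, Proposition 4.1 bounds the right side in $L^{4/3}(\Omega\times[0,\tau])$. Young's inequality gives $\mathbb E\|D_h(\zeta v)\|_{L^2_tH^{-2}}\lesssim h^{3/4}$. Interpolating with (6.2),
$$\mathbb E\|D_h(\zeta v)\|_{L^2_tH^{\nu'}}\lesssim h^{\frac12+\frac\theta4},\qquad \nu'=(1-\theta)(r'-1)-2\theta.$$
Choose $\theta>0$ so small that $\nu'>-\frac34$.

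On the event $\{\tau=T\}$ use the Besov embedding
$$\|f\|_{X^{\nu',b}}\lesssim\|f\|_{L^2_TH^{\nu'}}+\int_0^Th^{-1-b}\|D_hf\|_{L^2([0,T-h];H^{\nu'})}\,dh.$$
For $b<\frac12+\frac\theta4$, the right side has finite expectation on this event when $f=\zeta(\cdot-y)v$. This expectation tends to zero as $|y|\to\infty$ by dominated convergence, because $[\zeta(\cdot-y)v]_{\nu'}\to0$. Finally let $A\to\infty$. ∎

Choose $-\frac34<\nu<\nu'$ and $b=\frac12+\delta$, with $\delta<(\nu'-\nu)/2$ small enough for Section 5 and Lemma 6.1. Let $\chi=\chi_y$ equal $1$ on $[-y,y]$ and vanish outside $[-y-1,y+1]$, with its two edges translates of fixed smooth profiles. By Lemma 6.1, $v_y=\chi v$ belongs to $X^{\nu,b}$. It has zero initial value and solves
$$\mathcal Av_y=3\partial\big(v_y(v_y+2u^*)\big)+G_y, \tag{6.3}$$
where
$$G_y=[\partial^3,\chi]v+3\partial\big((\chi-\chi^2)v^2\big)-3\chi'v(v+2u^*).$$

We claim that $G_y\to0$ in $X^{\nu,b-1}$, in probability, as $y\to\infty$. Each term is supported near $\pm y$, so Lemma 6.1 applies to its factors $v$.

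- The first term tends to zero in $L^2_TH^{\nu'-1}=X^{\nu'-1,0}$ by (2.1). By the dual of (2.1), it also tends to zero in $X^{\nu',-b'}$ for every $b'>\frac12$. Interpolation gives $X^{\nu,b-1}$, since $\delta<(\nu'-\nu)/2$.
- The second term, and $P_{>1}$ of the third, are handled by (5.1).
- For $P_1$ of the third term, use $\|P_1g\|_{X^{\nu,b-1}}\lesssim\|g\|_{L^{4/3}_tL^1_x}$ and $\|\zeta f\|_{L^{8/3}_tL^2_x}\lesssim\|f\|_{\mathcal X}$. The latter follows by interpolating $L^\infty_tH^{-3/4}$ and $L^2_tH^{1/4}$.

This proves the claim. When $G_y$ is small in terms of $\|u^*\|_{\mathcal X}$, (5.2) with $q=6u^*$ and a contraction give a solution of (6.3) of norm $O(\|G_y\|_{X^{\nu,b-1}})$. Applying (5.2) to the difference shows that this solution is $v_y$. Hence $\chi_yv\to0$ in $X^{\nu,b}$ in probability, and $v=0$ almost surely. Theorem 1 is proved. ∎

## 7. Proof of Theorem 2

Let $\mathcal D=(0,1)^2$. A *subsolution* is a pair $(u,\mathcal R)$ with $u\in C^\infty([0,1];H^\infty)$, $u(0)=0$, $0\le\mathcal R\in C_c^\infty(\mathcal D)$, and
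$$\mathcal Au=3\partial(u^2+\mathcal R).$$
For $V\in C_c^\infty(\mathcal D)$, the function $u+V_x$ solves the same equation with $\mathcal R$ replaced by
$$\widetilde{\mathcal R}=\mathcal R+\tfrac13\mathcal AV-2uV_x-V_x^2. \tag{7.1}$$

**Lemma 7.1.** *There is an absolute constant $c_0>0$ with the following property. Let $u$ be bounded, let $J\times I\subset\mathcal D$ be an open rectangle, and let $m>0$ and $0\le r<\frac14$. Then there are $V_n\in C_c^\infty(J\times I)$ with $\|V_n\|_{L^\infty_tH^r}\to0$ such that, for large $n$,*
$$\tfrac13\mathcal AV_n-2u\,\partial V_n-(\partial V_n)^2\ge-m,\qquad \iint(\partial V_n)^2\ge c_0\,m|J||I|.$$

*Proof.* Fix $\gamma>0$ with $r+2\gamma<\frac14$. Divide $J$ into $n$ intervals of length $\ell=|J|/n$. Define real parameters $K,\lambda,A$ by
$$\lambda=K^{1/2},\qquad A=K^{2\gamma},\qquad A^2/\lambda=m\ell/8.$$
Then $K\to\infty$ as $n\to\infty$.

Let $\alpha(x)=\eta(4(x-x_I)/|I|)$, where $x_I$ is the midpoint of $I$, and let $H(z)=\int_{-\infty}^z\eta$. On each of the $n$ time intervals, measure $t$ from its midpoint. Put $z=\lambda(x+3K^2t)$ and $g=\alpha(x)\eta(z)$. Define $V=V^{\rm osc}+V^{\rm cor}$ by
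$$V^{\rm osc}=Ag\cos(Kx+K^3t),\qquad V^{\rm cor}=\frac{3A^2}\lambda\,\alpha(x)\big(H(z)-H(4t/\ell)\big).$$
Since $\ell\gg K^{-2}$, both terms vanish for $|t|\ge\ell/4$. The pieces therefore join to a function in $C_c^\infty(J\times I)$.

The bound $|\eta^{(j)}|\lesssim\eta(1+|\log\eta|)^{2j}$ implies $|\eta^{(j)}|\lesssim K^{\gamma/2}\eta+K^{-100}$. Hence, for $i,j\le3$,
$$|\alpha^{(i)}(x)\eta^{(j)}(z)|\lesssim K^\gamma g+K^{-50}.$$
We have
$$\mathcal A\big(ge^{i(Kx+K^3t)}\big)=e^{i(Kx+K^3t)}\big(-3K^2\alpha'\eta(z)+3iKg_{xx}+g_{xxx}\big).$$
Since $K\lambda^2=K^2$ and $A^2/\lambda\to0$, the following hold uniformly in $(t,x)$:
$$\begin{aligned}|\mathcal AV^{\rm osc}|&\lesssim AK^{2+\gamma}g+o(1),\\ |\partial^3V^{\rm cor}|&\lesssim A^2K^{1+\gamma}g+o(1),\\ V_x&=-AKg\big(\sin(Kx+K^3t)+o(1)\big)+o(1),\\ \tfrac13\partial_tV^{\rm cor}&=3A^2K^2g-\frac{4A^2}{\lambda\ell}\,\alpha\,\eta(4t/\ell)\ \ge\ 3A^2K^2g-\frac m2.\end{aligned}$$
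Since $0\le g\le1$, we have $V_x^2\le(2+o(1))A^2K^2g+o(1)$. Also $AK^{2+\gamma}=K^{-\gamma}A^2K^2$. Therefore
$$\tfrac13\mathcal AV-2uV_x-V_x^2\ge(1-o(1))A^2K^2g-\frac m2-o(1)\ge-m.$$

On each time interval, $\iint g^2=\|\alpha\|^2\|\eta\|^2/(3K^2\lambda)$. For fixed $x$, the sine oscillates in $z$ with frequency $K/(3\lambda)\to\infty$. Hence
$$\iint V_x^2=\frac{nA^2}{6\lambda}\|\alpha\|^2\|\eta\|^2+o(1)=\frac{\|\eta\|^4}{192}\,m|J||I|+o(1).$$
Finally, $\|V(t)\|\lesssim A\lambda^{-1/2}$ and $\|V(t)\|_{H^1}\lesssim KA\lambda^{-1/2}$. So $\|V(t)\|_{H^r}\lesssim K^{r+2\gamma-1/4}\to0$. ∎

Let $(u,\mathcal R)$ be a subsolution with $\mathcal R\not\equiv0$. Choose finitely many disjoint open rectangles $Q_i\subset\mathcal D$ and numbers $m_i>0$ such that $\mathcal R\ge m_i$ on $Q_i$ and $\sum m_i|Q_i|\ge\frac12\iint\mathcal R$. Let $V$ be the sum of the corresponding functions from Lemma 7.1. Then $\widetilde{\mathcal R}\ge0$, so $(u+V_x,\widetilde{\mathcal R})$ is a subsolution. Integrating (7.1) gives
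$$\iint\widetilde{\mathcal R}=\iint\mathcal R-\iint V_x^2+2\iint u_xV.$$
The last term tends to zero as $n\to\infty$. Thus, for large $n$,
$$\iint\widetilde{\mathcal R}\le\Big(1-\frac{c_0}3\Big)\iint\mathcal R,\qquad \iint V_x^2\le2\iint\mathcal R, \tag{7.2}$$
and $\|V_x\|_{L^\infty_tH^{r-1}}$ is as small as we wish.

To start, take a small nonzero $0\le\mathcal R_0\in C_c^\infty(\mathcal D)$. The classical energy method gives a smooth solution $u^{(0)}$ on $[0,1]$ of $\mathcal Au=3\partial(u^2+\mathcal R_0)$ with zero data. It is nonzero because $\partial\mathcal R_0\ne0$.

Now iterate, with $s_j\uparrow-\frac34$, $s_j\geq-1$, and
$$\|u^{(j+1)}-u^{(j)}\|_{C_tH^{s_j}}\le2^{-j-2}\|u^{(0)}\|_{C_tH^{-1}}.$$
(If some $\mathcal R_j$ vanishes, keep $u^{(j)}$ from then on.) By (7.2), $\mathcal R_j\to0$ geometrically in $L^1_{t,x}$, and $u^{(j)}$ converges in $L^2_{t,x}$. It also converges in $C_tH^s$ for every $s<-\frac34$. The limit satisfies (1.2) with zero data. Its distance from $u^{(0)}$ in $C_tH^{-1}$ is at most half the norm of $u^{(0)}$, so it is nonzero. ∎

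## 8. Proof of Theorem 3

The set $H^1\times\mathcal H^1_a$ is dense in $H^s\times\mathcal H^s_a$. Let $(u_0^n,\phi^n)$ be a sequence in this set that converges in $H^s\times\mathcal H_a^s$. It suffices to show that the solutions $u^n$ are Cauchy in probability in $C_TH^s\cap L^2_TL^2_{\rm loc}$.

Let $\bar u^n$ be the solution with data $u_0^n$ and no noise. Fix a large $\kappa$ that is admissible for all $\bar u^n(t)$. By Proposition 4.2(a), we may compare $u^n$ and $u^m$ on $[0,\tau]$, where $\tau$ is the smaller of their times $\tau^\kappa$. Constants below are independent of $n$ and $m$. Let $w^n=\Gamma_\kappa(u^n)$ and $\bar w^n=\Gamma_\kappa(\bar u^n)$. By (Q4),
$$\epsilon_{nm}:=\|\bar w^n-\bar w^m\|_{C_TL^2}+\|\phi^n-\phi^m\|_{\mathcal H^{-1}_a}\to0\qquad(n,m\to\infty).$$

**The weighted equation.** The operator $S_a(t)=e^{ax}S(t)e^{-ax}$ has symbol $\exp t(i\xi^3-3a\xi^2-3ia^2\xi+a^3)$. For $0<t\le T$,
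$$\|(\partial-a)S_a(t)\|_{L^1+L^2\to L^\infty}\lesssim t^{-3/4},\qquad \|S_a(t)\|_{L^2\to H^{3/4}}\lesssim t^{-3/8}. \tag{8.1}$$
The bounds on $L^2$ follow directly from the symbol. On $L^1$, van der Corput's lemma bounds the kernel by $\sum_KK^{1/2}t^{-1/2}e^{-cK^2t}\lesssim t^{-3/4}$.

Put $h^n=e^{ax}(w^n-\bar w^n)$ and $q^n=\int_0^1F'\big(\bar w^n+\theta(w^n-\bar w^n)\big)d\theta$. Then $q^n$ is bounded in $L^1+L^2$, and (2.5) gives
$$h^n(t)=\int_0^tS_a(t-t')\Big[(\partial-a)(q^nh^n)\,dt'+e^{ax}\mu^n\,dt'+\sum_ke^{ax}\sigma^n_k\,dB_k\Big]. \tag{8.2}$$
By (2.6), $\|e^{ax}\mu^n\|$ and $\sum_k\|e^{ax}\sigma_k^n\|^2$ are bounded.

We first check that the weighted quantities are finite. Since $w^n,\bar w^n\in C_tH^2$, we may stop when $\|q^n\|_{W^{1,\infty}}$ reaches a large constant. Apply Itô's formula to $\int\varphi(w^n-\bar w^n)^2$ with $\varphi=e^{2ax}/(1+\varepsilon e^{2ax})$. Here $\varphi'\ge0$ and $\varphi'+|\varphi'''|\lesssim\varphi$. Gronwall's inequality and $\varepsilon\to0$ show that $h^n$ is square integrable in $L^\infty_tL^2\cap L^2_tH^1$ up to that stopping time. This justifies (8.2). The estimates below do not depend on the extra stopping, which is then removed by monotone convergence.

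By (8.1), Cauchy–Schwarz, and Itô's isometry in $H^{3/4}\subset L^\infty$, the integrable function $f(t)=\mathbb E\,\mathbf 1_{t\le\tau}\|h^n(t)\|^2_{L^\infty}$ satisfies
$$f(t)\lesssim\int_0^t(t-t')^{-3/4}(1+f(t'))\,dt'.$$
The singular Gronwall inequality gives $f\lesssim1$.

**Differences.** Let $d=\|h^n-h^m\|_{L^\infty}$. We use
$$w^n-w^m=e^{-ax}(h^n-h^m)+(\bar w^n-\bar w^m).$$
Since $F$ is cubic and $e^{-ax}h^m$ is bounded in $L^2$,
$$\|q^nh^n-q^mh^m\|_{L^1+L^2}\lesssim d+\epsilon_{nm}\|h^m\|_{L^\infty}.$$
By (2.2) and (2.3), for any $g$,
$$\big\|e^{ax}\mathcal T_{w^n}\big((w^n-w^m)g\big)\big\|\lesssim d\,\|g\|+\epsilon_{nm}\|e^{ax}g\|.$$
The resolvent identity $\mathcal T_{w^n}-\mathcal T_{w^m}=-2\mathcal T_{w^n}(w^n-w^m)\mathcal T_{w^m}$ then gives
$$\sum_k\|e^{ax}(\sigma^n_k-\sigma^m_k)\|^2+\|e^{ax}(\mu^n-\mu^m)\|^2\lesssim d^2+\epsilon_{nm}^2.$$
Subtract the equations (8.2) and repeat the Gronwall argument. We get
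$$\mathbb E\int_0^\tau\|h^n-h^m\|^2_{L^\infty}dt\lesssim\epsilon_{nm}^2.$$

**Conclusion.** Thus $w^n-w^m\to0$ in $L^2(\Omega\times[0,\tau];L^2_{\rm loc})$. The spatial tails of $w^n$ are uniformly small, by the proof of Proposition 4.2(d). Hence $u^n-u^m\to0$ in $L^2(\Omega\times[0,\tau];H^{-1})$.

Each $\Gamma_\lambda$ is Lipschitz, so Proposition 4.2(c) upgrades this to convergence in $L^2(\Omega\times[0,\tau];L^2_{\rm loc})$. By (1.2), for every test function $\chi$,
$$\sup_{t\le\tau}|\langle u^n-u^m,\chi\rangle|\to0\quad\text{in probability}.$$
The operator $\mathbf 1_{|x|\le2Y}P_{\le K}$ is compact on $L^2$. Applying it to $R_\kappa(u^n-u^m)$ and using Proposition 4.2(b),(d), we get convergence in $C([0,\tau];H^{-1})$ in probability. One more application of (b) gives convergence in $C([0,\tau];H^s)$. The limit is adapted and satisfies (1.2). ∎
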